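\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{co}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\sgn}{sgn}

\title{Convergence of Renormalization for $C^2$ Unimodal Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Feigenbaum--Coullet--Tresser universality holds for all
$C^2$ unimodal maps with a non-degenerate critical point. If such a map is
infinitely renormalizable of period doubling type, its renormalizations
converge in the $C^2$-norm to the analytic Feigenbaum function. This
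function is therefore the only $C^2$ fixed point of renormalization with a
non-degenerate critical point, which answers a question of Chandramouli,
Martens, de Melo and Tresser \cite{cmmt}. More generally, we obtain a priori
bounds and convergence for every bounded combinatorial type. Earlier results
required a H\"older or integrability condition on the second derivative,
and convergence is known to fail in the class $C^{1+\mathrm{Lip}}$.\\

\noindent{\bf Subject Class:} Primary 37E20. Secondary 37E05
\end{abstract}

\section{Introduction}

Consider an interval map with one maximum, at the end of a cascade of period
doublings. Feigenbaum \cite{feig} and Coullet and Tresser \cite{ct} observed
that its iterates of order $2^n$, magnified around the maximum, approach a
function which does not depend on the map. This article is about the amount
of smoothness which the phenomenon requires.

Let $\cU$ be the set of $C^2$ maps $f$ of a compact interval into itself
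which have exactly one critical point, located at the interior point $0$,
and which satisfy $f''(0)<0$. A closed interval $Z$ containing $0$ in its
interior is {\it restrictive} of period $q\geq2$ if
$Z,f(Z),\dots,f^{q-1}(Z)$ have disjoint interiors, $f^q(Z)\subset Z$ and
$f^q(\partial Z)\subset\partial Z$. The map $f$ is {\it infinitely
renormalizable of type bounded by $N$} if it has restrictive intervals
$Z_n\supset Z_{n+1}\supset\cdots$, defined for all large $n$, whose periods
satisfy $q_{n+1}/q_n\in\{2,\dots,N\}$. {\it Period doubling} is the case
$q_n=2^n$. The renormalizations of $f$ are the functions
\[
R^nf(x)=\frac{f^{q_n}(\sigma_nx)}{\sigma_n},\qquad
\sigma_n=f^{q_n}(0),\quad x\in[-1,1],
\]
which are defined for large $n$. Two such maps have {\it the same
combinatorics} if their periods agree and their critical orbits are ordered
in the same way.

Lanford \cite{lanford} proved that period doubling renormalization has an
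analytic hyperbolic fixed point $f_*$. The global theory for analytic maps
is due to Sullivan \cite{sullivan}, McMullen \cite{mcmullen} and Lyubich
\cite{lyubich}. Hyperbolicity was extended to classes $C^{2+\alpha}$ by Davie
\cite{davie} and by de Faria, de Melo and Pinto \cite{fmp}. De Melo and
Pinto \cite{mp} proved exponential convergence for maps $\Phi(x^2)$, where
$\Phi$ is a $C^2$ diffeomorphism. This last hypothesis is stronger than
$f\in\cU$, since it forces $f''(x)-f''(0)=O(x^2)$.

The closest work to ours is that of Chandramouli, Martens, de Melo and
Tresser \cite{cmmt}, who approached the threshold of smoothness from both
sides. On $C^{1+\mathrm{Lip}}$ maps with a quadratic tip, renormalization
has fixed points other than $f_*$, and they showed that it has infinite
entropy. On the other hand, they proved that $R^nf\to f_*$ in a subclass
$C^{2+|\cdot|}$ of $\cU$. This subclass is defined by an integrability
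condition on $f''$ at the critical point, which they describe as the minimum
needed by the classical proofs of a priori bounds. In $\cU$ itself they found
maps for which the convergence is arbitrarily slow, and they left open
whether the fixed point is unique.

We show that no additional condition is needed. If $f,\tilde f\in\cU$ are
infinitely renormalizable of bounded type and have the same combinatorics,
then
\[
\|R^nf-R^n\tilde f\|_{C^2([-1,1])}\longrightarrow0 .
\]
This is Theorem \ref{main}. In particular $f_*$ attracts every map of period
doubling type in $\cU$, and so it is the only fixed point there.

The difficulty lies in the a priori bounds. An interval $S$ close to $0$
contributes to the distortion of cross-ratios an error which is small
compared with its {\it mass}
\[
m(S)=\int_S\frac{dz}{|z|},
\]
but which need not be any smaller. Thus the classical argument \cite{ms}
would need a bound on the total mass $M_n$ of the orbit of $Z_n$, and such a
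bound is normally deduced from the a priori bounds. We avoid this circle by
using only cross-ratios in which one of the two intervals lies in a gap, that
is, in the set which is discarded between the levels $n$ and $n+1$. The error
is then small compared with the discarded mass. Either the error is
negligible, and then $M_{n+1}$ is bounded, or so much mass is discarded that
$M_{n+1}\leq M_n$. Once $M_n$ is bounded, all accumulation points of
$\{R^nf\}$ are analytic, and the theorem of Sullivan and McMullen identifies
them. That theorem is the only deep result we use.

We write $|S|$ for the Lebesgue measure of $S$. The {\it distortion} of a
diffeomorphism $F$ on an interval is the oscillation of $\log|F'|$ there.
Constants may depend on $f$ and $N$, but never on $n$.

\section{Blocks and Distortion}\label{blocks}

In this section we describe one step of renormalization and the way it
changes the mass. We fix $f\in\cU$, infinitely renormalizable of type
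bounded by $N$.

Put $v=f(0)$. Extend $f$ to a $C^2$ map of $\R$, without new critical points,
equal to $v-x^2$ for large $|x|$. The function
$\varphi(x)=\sgn(x)\sqrt{v-f(x)}$ is a $C^1$ diffeomorphism of $\R$, of class
$C^2$ away from $0$, and
\[
\frac{x\varphi''(x)}{\varphi'(x)}
=\frac{xf''(x)}{f'(x)}-\frac{x\varphi'(x)}{\varphi(x)}
\longrightarrow0\qquad(x\to0).
\]
Let $\psi=\varphi^{-1}$ and $\omega=\log\psi'$. For an interval $T$, put
\[
\eps(T)=\max\Big(\osc_T\omega,\ \sup_{z\in T\setminus\{0\}}|z\omega'(z)|\Big),
\qquad \kappa=1+\eps(\R).
\]
Then $\kappa$ is finite and $\eps([-r,r])\to0$ as $r\to0$. Until the last
step of the proof we work with the even map
\[
g(z)=\varphi\circ f\circ\psi(z)=\varphi(v-z^2),
\]
and $Z_n$ denotes its restrictive intervals.

Fix $n$, and write $Z=Z_n$, $Z'=Z_{n+1}$, $q=q_n$, $k=q_{n+1}/q_n$ and
$h=g^q|_Z$. The map $h$ is a strictly monotone function of $z^2$. If $Z$ were
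not symmetric, $h$ would send its endpoints to different endpoints, and
$h(0)$ would lie outside $Z$. Hence $Z=[-\beta,\beta]$ and
$Z'=[-\beta',\beta']$, with $\beta'<\beta$. We orient $Z$ so that
$h(\pm\beta)=-\beta$. Then
\begin{equation}\label{value}
\beta'\leq h(0)<\beta .
\end{equation}
Indeed $h(0)\notin\inter Z'$, and if $h(0)\leq-\beta'$ or $h(0)=\beta$, then
$h^k(0)\notin Z'$.

For $1\leq j\leq q$, let $Z^{(j)}$ be the closure of the component of
$g^{-(q-j)}(\inter Z)$ which contains $g^j(0)$. These intervals are the
{\it blocks of level $n$}, and $Z^{(q)}=Z$. The orbit of $\partial Z$ never
enters $\inter Z$, so the blocks with $j<q$ do not meet $\inter Z$. The
following standard facts result from this. For $j<q$, the map $g$ sends
$Z^{(j)}$ diffeomorphically onto $Z^{(j+1)}$. The blocks have disjoint
interiors, and $g^{-1}(Z^{(1)})=Z$. Every block of level $n+1$ lies in a
block of level $n$.

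Let $\pi_j:Z\to Z^{(j)}$ be the inverse of $g^{q-j}$, and write
$S^{(j)}=\pi_j(S)$ for $S\subset Z$. We have
\begin{equation}\label{chain}
\pi_j=\pm\sqrt{v-\psi\circ\pi_{j+1}},\qquad\text{and we put}\qquad
U=v-\psi\circ\pi_1 .
\end{equation}
The map $U$ is a decreasing diffeomorphism on $Z$, and $U(h(z))=z^2$. Going
through the factors in (\ref{chain}), we see that on an interval
$S\subset Z$ the distortions of $U$ and of every $\pi_j$ are at most
\begin{equation}\label{dist}
\eps(Z)+\kappa\sum_{j<q}m(S^{(j)}).
\end{equation}

There are $k$ blocks of level $n+1$ inside $Z$. We call them the
{\it children} $X_1,\dots,X_k$, numbered so that $h^i(0)\in\inter X_i$. Thus
$X_k=Z'$, and the blocks of level $n+1$ are the intervals $X_i^{(j)}$. For
$i<k$, the map $h$ sends $X_i$ homeomorphically onto $X_{i+1}$, while
$h^{-1}(X_1)=Z'$. In particular $h$ sends endpoints of children to endpoints
of children. The child $X_1$ lies in $[\beta',\beta]$, its left endpoint is
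$h(\beta')$, and the other children lie to its left. Consequently
\begin{equation}\label{tip}
U(X_1)\supset[0,\beta'^2],\qquad
U(S)\subset[\beta'^2,\beta^2]\ \text{ if $S\subset Z$ lies to the left of $X_1$}.
\end{equation}

The {\it gap set} is $\Gamma=Z\setminus\bigcup_i\inter X_i$. It satisfies
$h^{-1}(\Gamma)\subset\Gamma$. Since $h$ is even and sends different children
into different children,
\begin{equation}\label{mirror}
-X_i\subset\Gamma\qquad\text{for } i<k .
\end{equation}
So at least one of $z$ and $-z$ belongs to $\Gamma$ whenever
$\beta'\leq z\leq\beta$. We now define
\[
M_n=\sum_{j<q}m(Z^{(j)}),\quad E_n=\sum_{j<q}m(\Gamma^{(j)}),\quad
G_n=\sum_{i<k}m(X_i),\quad p_n=\log\frac{\beta}{\beta'} .
\]
The number $E_n$ is the mass discarded at this step and $G_n$ is the mass
gained. By the description of the blocks and by (\ref{mirror}),
\begin{equation}\label{balance}
M_{n+1}=M_n-E_n+G_n,\qquad G_n\leq p_n .
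\end{equation}

\begin{lemma}\label{shrink}
The ratio $\lambda_n=\beta'/\beta$ satisfies
$\lambda_n^3\leq e^{\kappa(1+M_n)}(1-\lambda_n)^2$. Moreover $|Z_n|\to0$.
\end{lemma}

\begin{proof}
By (\ref{tip}), the mean of $|U'|$ is at least $\beta'^2/(\beta-\beta')$ on
$X_1$ and at most $(\beta^2-\beta'^2)/(2\beta')$ on $Z'$. The inequality now
follows from (\ref{dist}). If $|Z_n|$ did not tend to $0$, then $\sum p_n$
would converge. We would have $\lambda_n\to1$, and $M_n$ would be bounded by
(\ref{balance}). This contradicts the inequality.
\end{proof}

\section{Cross-ratios and Gaps}

We show here that cross-ratios which involve a gap are controlled by $E_n$,
whatever the size of $M_n$.

Let $I$ and $J$ be disjoint compact intervals, and let $K$ be the closed
interval between them. We use the cross-ratio in the form
\[
\cL(I,J)=\int_I\int_J\frac{dx\,dy}{(x-y)^2}
=\log\frac{(|I|+|K|)(|J|+|K|)}{|K|\,(|I|+|J|+|K|)} .
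\]
It satisfies
\begin{equation}\label{flank}
\cL(I,J)\leq\log\Big(1+\frac{\min(|I|,|J|)}{|K|}\Big).
\end{equation}
Since $4xy/(x^2-y^2)^2\leq1/(x-y)^2$ for distinct $x,y\geq0$, taking square
roots does not decrease $\cL$. The next lemma deals with $\psi$. Its point is
that the mass of only one of the two intervals appears.

\begin{lemma}\label{onesided}
If $I$ and $J$ lie in an interval $T$, then
\[
|\cL(\psi I,\psi J)-\cL(I,J)|\leq\eps(T)\min\big(2,\ 4e^{\kappa}m(I)\big).
\]
\end{lemma}

\begin{proof}
The bound $2\eps(T)$ follows from the formula with four lengths. For the
other bound, let $p_1,p_2$ be the endpoints of $J$. Then
\[
\cL(I,J)=\Big|\int_I\Big(\frac1{z-p_1}-\frac1{z-p_2}\Big)dz\Big| ,
\]
and $\cL(\psi I,\psi J)$ is given by the same formula, with $1/(z-p)$
replaced by $\psi'(z)/(\psi(z)-\psi(p))$. By the mean value theorem,
\[
\frac{\psi'(z)}{\psi(z)-\psi(p)}-\frac1{z-p}
=\frac{e^{\omega(z)-\omega(\zeta)}-1}{z-p}
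\]
for some $\zeta$ between $z$ and $p$. We have
$|\omega(z)-\omega(\zeta)|\leq2\eps(T)|z-p|/|z|$. This follows from the bound
on $\omega'$ when $|z-p|\leq|z|/2$, and from the bound on the oscillation
otherwise. So the last display is at most $2e^\kappa\eps(T)/|z|$ in absolute
value. It remains to integrate over $I$ for $p=p_1$ and $p=p_2$.
\end{proof}

Let us define the total error
\[
\eta_n=2\eps(Z)+4e^\kappa\sum_{j<q}\eps(Z^{(j)})\,m(\Gamma^{(j)}).
\]

\begin{lemma}\label{pull}
If $I\subset\Gamma$ and $J\subset Z$ are disjoint compact intervals, then
$\cL(UI,UJ)$ and all the numbers $\cL(I^{(j)},J^{(j)})$ are at least
$\cL(I,J)-\eta_n$. Moreover
\begin{equation}\label{small}
\lim_{n\to\infty}\frac{\eta_n}{1+E_n}=0 .
\end{equation}
\end{lemma}

\begin{proof}
For the first assertion, apply Lemma \ref{onesided} to each factor $\psi$ in
(\ref{chain}). For the second, fix $l$ and let $n>l$. The blocks contained in
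$Z_l$, including $Z$, contribute at most $4e^\kappa\eps(Z_l)(1+E_n)$ to
$\eta_n$. Let $E_n'$ be the part of $E_n$ which comes from the other blocks.
These lie in non-central blocks of level $l$, and the sets $\Gamma^{(j)}$ of
different levels have disjoint interiors. Hence $\sum_{n>l}E_n'\leq M_l$, and
so $E_n'\to0$. The upper limit of the quotient in (\ref{small}) is therefore
at most $4e^\kappa\eps(Z_l)$. By Lemma \ref{shrink}, this tends to $0$ as
$l\to\infty$.
\end{proof}

Let $\Lambda>0$. We say that a closed interval $K\subset Z$ is
{\it $\Lambda$-protected} if it is the interval between two intervals
$I,J\subset Z$ such that one of them lies in $\Gamma$ and
$\cL(I,J)\geq\Lambda+\eta_n$. We call $I$ and $J$ the {\it flanks} of $K$.

\begin{lemma}\label{protected}
If $K$ is $\Lambda$-protected and $\tau=e^\Lambda-1$, then
\[
\sum_{j<q}m(K^{(j)})\leq\frac{2\tau+1}{\tau^2}\,E_n .
\]
\end{lemma}

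\begin{proof}
Let $I$ be the flank in $\Gamma$, and let $j<q$. By Lemma \ref{pull} and
(\ref{flank}), both $I^{(j)}$ and $J^{(j)}$ have length at least
$\tau|K^{(j)}|$. Let $u$ be the distance from $K^{(j)}$ to $0$. The block
$Z^{(j)}$ does not contain $0$, so $u\geq\tau|K^{(j)}|$. On the part of
$I^{(j)}$ of length $\tau|K^{(j)}|$ which is adjacent to $K^{(j)}$, we
therefore have $|z|\leq(2+1/\tau)u$. Thus
\[
m(\Gamma^{(j)})\geq\frac{\tau|K^{(j)}|}{(2+1/\tau)u}
\geq\frac{\tau^2}{2\tau+1}\,m(K^{(j)}).\qedhere
\]
\end{proof}

Next we construct protected intervals around all the children. Put
\[
\chi(t)=2\log\cosh(t/4),\qquad t\geq0 .
\]
This function is strictly increasing and $1$-Lipschitz, with $\chi(0)=0$. As
$\chi(t)\geq t/2-\log4$, its $N$-th iterate satisfies
$\chi^N(t)\geq2^{-N}t-3$. For $0<a<b$ we have
\begin{equation}\label{sym}
\cL([-b,-a],[a,b])=\chi\big(\log(b^2/a^2)\big).
\end{equation}
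The endpoints of the children and the points $h(0),\dots,h^k(0)$ will be
called {\it marked points}. There are at most $3N$ of them.

\begin{lemma}\label{annulus}
Let $\beta'\leq a<b\leq\beta$, and suppose that no marked point satisfies
$a<|z|<b$. Suppose also that
\[
\Lambda=\chi^N\big(2\log(b/a)\big)-N\eta_n>0 .
\]
Then there are $\Lambda$-protected intervals $K_0=[-a,a],K_1,\dots,K_{k-1}$
such that:
\begin{enumerate}
\item $K_s\supset X_{k-s}$, and $h(K_s)\subset K_{s-1}$ for $s\geq1$;
\item no endpoint of a child is interior to a flank of $K_s$;
\item if $0\in K_s$, then $K_s=-K_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct by induction $K_s$, its left flank $I_s$ and its right flank
$J_s$, in such a way that $h^s$ maps each flank homeomorphically onto $[a,b]$
or $[-b,-a]$. This implies the second point, because the set of endpoints of
children is invariant. Each flank therefore lies in $\Gamma$ or in one child.
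We start with $I_0=[-b,-a]$ and $J_0=[a,b]$. By (\ref{mirror}), one of them
lies in $\Gamma$.

Let $s\leq k-2$ and write $\cL_s=\cL(I_s,J_s)$. The point $h(0)$ is not
interior to a flank of $K_s$, since $h^{s+1}(0)$ is marked. Also $K_s$
contains $X_{k-s}$, which lies to the left of $X_1$. This leaves two cases.

In the first case, $J_s$ lies to the left of $h(0)$. We pull back the three
intervals by the branch $\pm\sqrt U$ of $h^{-1}$ which sends $X_{k-s}$ to
$X_{k-s-1}$. The flank in $\Gamma$ is sent into $\Gamma$, the interval
$K_{s+1}$ does not contain $0$, and $\cL_{s+1}\geq\cL_s-\eta_n$ by Lemma
\ref{pull}.

In the second case, $h(0)\in K_s$. We put $K_{s+1}=h^{-1}(K_s)$ and take the
two preimages of $I_s$ as flanks. The interval $K_{s+1}$ is symmetric, and it
contains $X_{k-s-1}$ and $Z'$. So one of its flanks lies in $\Gamma$, by
(\ref{mirror}). Write $U(I_s)=[y_1,y_2]$. Since $U(K_s)\supset[0,y_1]$, Lemma
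\ref{pull} and (\ref{flank}) give $\log(y_2/y_1)\geq\cL_s-\eta_n$. By
(\ref{sym}), $\cL_{s+1}=\chi(\log(y_2/y_1))$.

In both cases $\cL_{s+1}\geq\chi(\cL_s)-\eta_n$. It follows by induction that
\[
\cL_s\geq\chi^{s+1}\big(2\log(b/a)\big)-s\eta_n\geq\Lambda+\eta_n .\qedhere
\]
\end{proof}

\section{A priori bounds and accumulation points}

We now prove that $M_n$ is bounded, and deduce that the return maps
accumulate only on analytic maps. Two degenerate situations must be handled
first: a child may have a large mass, or $Z'$ may fill almost all of $Z$. The
next two lemmas show that in both situations more mass is discarded than
gained.

\begin{lemma}\label{gain}
There is a constant $C_1$ such that
$G_n\leq C_1\big(1+\eta_n+\log(1+E_n)\big)$.
\end{lemma}

\begin{proof}
Let $i<k$. Write $X_i=\pm[x_1,x_2]$ with $0<x_1<x_2$, and let
$\ell=m(X_i)=\log(x_2/x_1)$. As $\chi^N(\ell)\geq2^{-N}\ell-3$, it suffices to
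show that the two inequalities
\[
\ell>2N(3\kappa+\log4),\qquad \chi^N(\ell)-N\eta_n\geq\log(3+2E_n)
\]
cannot both hold. Suppose that they do.

By (\ref{mirror}), $h^i(0)$ is the only marked point with $x_1<|z|<x_2$. We
can therefore apply Lemma \ref{annulus} to an interval
$[a,b]\subset[x_1,x_2]$ with $\log(b/a)\geq\ell/2$. We obtain
$\Lambda$-protected intervals $K_r$ with $e^\Lambda-1\geq2+2E_n$. Lemma
\ref{protected} gives $\sum_{j<q}m(K_r^{(j)})\leq2$. By (\ref{dist}), the
distortion of $U$ on each $K_r$ is at most $3\kappa$.

For any interval $T$, we have $\sup_T2|z|\leq4|\{z^2:z\in T\}|/|T|$. Since
$h(z)=U^{-1}(z^2)$ and $h(K_r)\subset K_{r-1}$, we get
\begin{equation}\label{deriv}
\sup_{K_r}|h'|\leq4e^{3\kappa}\frac{|K_{r-1}|}{|K_r|},\qquad 1\leq r<k .
\end{equation}

Take $s=k-i$, so that $K_s\supset X_i$. By (\ref{flank}), the flanks of $K_s$
have length at least $2|X_i|$, which exceeds $4x_1$. If $K_s$ did not contain
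$0$, its flank on the side of $0$ would have an endpoint of $Z'$ in its
interior. This is excluded, so $K_s$ is symmetric and contains $[-x_2,x_2]$.
Thus $h^s(K_s)\subset K_0\subset K_s$, and (\ref{deriv}) gives
\[
\sup_{K_s}|(h^s)'|\leq(4e^{3\kappa})^N\frac{a}{x_2}
\leq(4e^{3\kappa})^Ne^{-\ell/2}<1 .
\]
Hence $h$ has only one periodic point in $K_s$. But $K_s$ contains a periodic
endpoint of $Z_{n+1}$ and a periodic endpoint of $Z_{n+2}$, a contradiction.
\end{proof}

\begin{lemma}\label{thin}
Let $\rho=1/(200\kappa)$. If $k\geq3$, $\eps(Z)\leq1/10$ and $p_n\leq\rho$,
then $E_n>\rho$.
\end{lemma}

\begin{proof}
Suppose that $E_n\leq\rho$. The {\it density} of an interval $S\subset Z$ will
mean $|S\cap\Gamma|/|S|$.

We first show that $U$ has distortion at most $\log2$ on every interval $S$
of density at least $1/16$. The argument is of the type introduced by
Schwartz \cite{schwartz}. We prove by descending induction on $j<q$ that
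\begin{equation}\label{sch}
m(S^{(j)})\leq64\,m(\Gamma^{(j)}).
\end{equation}
Assume this for the larger indices. As in (\ref{dist}), the map
$v-\psi\circ\pi_{j+1}$, which is the square of $\pi_j$, has distortion at most
$1/10+64\kappa\rho<\log2$ on $S$. Let $[y,y']$ be the image of $S$ under this
map. The image of $S\cap\Gamma$ has measure at least $(y'-y)/32$, hence mass
at least $(1-y/y')/32$. Squaring doubles the mass, so
\[
1-e^{-2m(S^{(j)})}\leq64\,m(\Gamma^{(j)})\leq\tfrac12 .
\]
Since $x\leq2(1-e^{-x})$ for $0\leq x\leq\log2$, this gives (\ref{sch}). The
bound on the distortion of $U$ now follows from (\ref{dist}).

Next, every interval $A=[z,\beta]\subset[\beta',\beta]$ which contains $X_1$
has density less than $1/8$. Otherwise, let $A^*$ be the interval of the same
length adjacent to $A$ on the left. The union $A\cup A^*$ has density at least
$1/16$, so (\ref{tip}) gives
\[
\beta'^2\leq|U(A)|\leq2|U(A^*)|\leq2(\beta^2-\beta'^2).
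\]
This is impossible for $p_n\leq\rho$.

In particular $[\beta',\beta]$ has density less than $1/8$. By
(\ref{mirror}), $B=[-\beta,-\beta']$ has density more than $7/8$. Let
$A=\sqrt{U(B)}$ be the positive preimage of $B$ under $h$. By (\ref{tip}), it
has the form $[z,\beta]\subset[\beta',\beta]$. The distortion of $\sqrt U$ on
$B$ is at most $\log2+\rho<\log3$, and $h^{-1}(\Gamma)\subset\Gamma$. So $A$
has density at least $7/24$.

To reach a contradiction it remains to check that $X_1\subset A$, that is,
$X_2\subset B$. Since $k\geq3$, we have $X_2\neq Z'$. If $X_2$ were to the
right of $Z'$, then $[h^2(0),h(0)]$ would be an invariant interval disjoint
from $Z'$. This contradicts $h^k(0)\in Z'$.
\end{proof}

\begin{pr}\label{bounded}
The sequence $M_n$ is bounded.
\end{pr}

\begin{proof}
The number $M_n$ depends only on $Z_n$. We may therefore treat the sequences
$\{Z_{2n}\}$ and $\{Z_{2n+1}\}$ separately. After replacing $N$ by $N^2$, this
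allows us to assume that $k\geq3$ at every level.

By Lemma \ref{gain} and (\ref{small}), there are constants $E_*$ and $C_2$
such that, for large $n$, we have $G_n\leq E_n$ if $E_n\geq E_*$, and
$G_n\leq C_2$ if $E_n<E_*$. For large $n$, Lemma \ref{thin} also gives
$G_n\leq p_n\leq E_n$ if $p_n\leq\rho$. By (\ref{balance}), it follows that
$M_{n+1}\leq M_n$ unless
\[
p_n>\rho\qquad\text{and}\qquad E_n<E_* .
\]

Consider this remaining case. The absolute values of the marked points cut
$[\beta',\beta]$ into at most $3N+1$ intervals. One of them, $[a,b]$,
satisfies $\log(b/a)\geq\rho/(3N+1)$. Put
\[
\gamma=\tfrac12\,\chi^N\Big(\frac{2\rho}{3N+1}\Big)>0,\qquad \tau=e^\gamma-1 .
\]
As $E_n<E_*$, we have $N\eta_n\leq\gamma$ for large $n$, by (\ref{small}).
Lemma \ref{annulus} places every child in a $\gamma$-protected interval, and
Lemma \ref{protected} gives
\[
M_{n+1}=G_n+\sum_{i\leq k}\sum_{j<q}m(X_i^{(j)})
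\leq C_2+N\,\frac{2\tau+1}{\tau^2}\,E_*=:C_3 .
\]
Thus $M_{n+1}\leq\max(M_n,C_3)$ for all large $n$.
\end{proof}

We return to the original sequence of intervals and put $M=\sup_nM_n$.

\begin{co}\label{geometry}
The ratios $\lambda_n=|Z_{n+1}|/|Z_n|$ stay in a compact subset of $(0,1)$.
The total length of the blocks of level $n$ tends to $0$ exponentially fast.
If $\xi$ is a bounded function on $\R\setminus\{0\}$ which tends to $0$ at
$0$, then
\begin{equation}\label{vanish}
\lim_{n\to\infty}\sum_{j<q_n}m(Z_n^{(j)})\sup_{Z_n^{(j)}}|\xi|=0 .
\end{equation}
\end{co}

\begin{proof}
By (\ref{dist}), the maps $U$ and $\pi_j$ have distortion at most
$D=\kappa(1+M)$ on $Z$. Lemma \ref{shrink} keeps $\lambda_n$ away from $1$.
Since $|U(Z)|\geq\beta^2$, we have $|h'(z)|\leq4e^D|z|/\beta$, and so
$|(h^k)'|\leq(4e^D)^N\lambda_n$ on $Z'$. By (\ref{value}) at level $n+1$, the
interval $h^k([0,\beta'])$ is longer than $\beta'$. Hence
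$\lambda_n\geq(4e^D)^{-N}$.

By (\ref{mirror}), $|\Gamma|\geq\beta-\beta'$. Every block therefore loses at
least the fraction $e^{-D}(1-\lambda_n)/2$ of its length at the next level,
which proves the second assertion. Finally, fix $l$. The blocks inside $Z_l$
contribute at most $M\sup_{Z_l\setminus\{0\}}|\xi|$ to the sum in
(\ref{vanish}). The mass of the other blocks is at most $2/|Z_l|$ times their
total length, and so it tends to $0$. We conclude by letting $l\to\infty$.
\end{proof}

Let $h_n(z)=h(\beta z)/\beta$ be the return map of level $n$, rescaled to
$[-1,1]$. Following Sullivan \cite{sullivan}, we compare it with a
composition of quadratic polynomials.

\begin{pr}\label{analytic}
Every subsequence of $\{h_n\}$ has a uniformly convergent subsequence. The
accumulation points are even maps in $\cU$. They are holomorphic in a fixed
complex neighborhood of $[-1,1]$, and form a compact set for uniform
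convergence there.
\end{pr}

\begin{proof}
By (\ref{chain}), $U^{-1}:U(Z)\to Z$ is a composition of $q$ maps
$y\mapsto\varphi(v-y)$ and of the $q-1$ maps $z\mapsto z^2$ on the non-central
blocks. Rescale all domains and ranges affinely to $[0,1]$, so that all the
factors become increasing and $-\beta\in Z$ corresponds to $0$. Call the
resulting composition $F_n$. Then
\[
h_n(z)=-1+2F_n\Big(\frac{1-z^2}{w_n}\Big),\qquad w_n=\frac{|U(Z)|}{\beta^2} .
\]
We have $1\leq w_n\leq2e^D$, because $U$ maps $[-\beta,h(0)]$, which is more
than half of $Z$, onto $[0,\beta^2]$.

The square on $Z^{(j)}$ becomes $Q_j(t)=t+b_jt(t-1)$, with
$|b_j|=\tanh(m(Z^{(j)})/2)$. Thus $\sum|b_j|\leq M/2$. Let $P_n$ be the
composition of the $Q_j$ alone. Each of the other factors is within
$e^{\delta}-1$ of the identity, where $\delta$ is its distortion. The sum of
these distortions tends to $0$, by $\eps(Z_n)\to0$ and by (\ref{vanish}) with
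$\xi(z)=z\omega'(z)$. Any composition of the $Q_j$ has Lipschitz constant at
most $e^{M/2}$ on $[0,1]$. Removing the other factors one at a time, beginning
with the outermost, we find that $F_n-P_n\to0$ uniformly.

At complex points within distance $1$ of $[0,1]$ we have
$|Q_j'|\leq1+3|b_j|$. So $P_n$ maps the $e^{-3M/2}$-neighborhood of $[0,1]$
into its $1$-neighborhood. Also $P_n'\geq e^{-M}$ on $[0,1]$. By Montel's
theorem, every subsequence of $\{h_n\}$ accumulates on a map
$-1+2P((1-z^2)/w)$, where $P$ and $w$ obey the same bounds. Such a map belongs
to $\cU$. The set of accumulation points is closed and uniformly bounded in a
complex neighborhood of $[-1,1]$, hence compact in a smaller one.
\end{proof}

\section{Second derivatives and uniqueness of the limit}

In this section we identify the accumulation points and then pass from
uniform convergence to convergence in $C^2$. We need the following known
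result on analytic maps.

\begin{thm}[Sullivan \cite{sullivan}, McMullen \cite{mcmullen}]\label{sm}
Let $\cK\subset\cU$ be a set of even maps of $[-1,1]$ which fix $-1$, are
holomorphic in a fixed complex neighborhood of $[-1,1]$, and are infinitely
renormalizable of type bounded by $N$, with $q_1\leq N$. Suppose that $\cK$ is
compact for uniform convergence in this neighborhood. Then
$\sup_{[-1,1]}|R^sH-R^s\tilde H|\to0$ as $s\to\infty$, uniformly over the
pairs $H,\tilde H\in\cK$ with the same combinatorics.
\end{thm}

The uniformity comes from two facts. By the complex bounds, after a number of
steps which depends only on $\cK$, all the renormalizations are
quadratic-like with modulus at least some $\mu>0$. (This form of the complex
bounds is stated in \cite[Section 2]{gy}.) For such maps, the constants in
McMullen's theorem on exponential convergence depend only on $N$ and $\mu$.
Our normalization of $R^s$ differs from the usual one by a bounded rescaling.

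From now on, $\tilde f\in\cU$ is a second map with the same combinatorics as
$f$, and the objects attached to it carry a tilde.

\begin{pr}\label{uniform}
The numbers $h_n(0)$ stay in a compact subset of $(0,1)$, and
$R^nf-R^n\tilde f\to0$ uniformly on $[-1,1]$.
\end{pr}

\begin{proof}
Let $\cK$ be the set of accumulation points of $\{h_n\}$ and of
$\{\tilde h_n\}$. Take any sequence $n_i\to\infty$. By Proposition
\ref{analytic} and a diagonal argument, we may assume that
$h_{n_i+s}\to H_s$ and $\tilde h_{n_i+s}\to\tilde H_s$ for every
$s\in\mathbb Z$. We may also assume that the ratios of periods, the
orientations and the scaling ratios at the levels $n_i+s$ converge.

By Corollary \ref{geometry}, the restrictive intervals do not degenerate in
the limit. So $H_s$ is infinitely renormalizable of type bounded by $N$, with
first period at most $N$, and its rescaled return maps are
$H_{s+1},H_{s+2},\dots$. The same holds for $\tilde H_s$. Every element of
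$\cK$ arises in this way, so Theorem \ref{sm} applies to $\cK$. By
(\ref{value}), the critical values of the maps in $\cK$ are positive. They are
less than $1$, because the critical orbit of an infinitely renormalizable map
is infinite. This proves the first assertion.

The order relations in the critical orbits pass to the limit, and they remain
strict because these orbits are infinite. Hence $H_{-s}$ and $\tilde H_{-s}$
have the same combinatorics. For every $s\geq1$,
\[
R^sH_{-s}(z)=\frac{H_0(H_0(0)z)}{H_0(0)}=\lim_{i\to\infty}R^{n_i}g(z),
\]
and the same formula holds with tildes. Letting $s\to\infty$ in Theorem
\ref{sm} shows that the two limits are equal. As the sequence $n_i$ was
arbitrary, $R^ng-R^n\tilde g\to0$ uniformly.

Finally, $R^nf=\Psi_n\circ R^ng\circ\Psi_n^{-1}$, where
$\Psi_n(z)=\psi(\varphi(\sigma_n)z)/\sigma_n$. The maps $\Psi_n$ tend to the
identity locally uniformly, since $\psi$ is $C^1$ and $\sigma_n\to0$. By the
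first assertion and the bound on $h'$ in the proof of Corollary
\ref{geometry}, the maps $R^ng$ are uniformly Lipschitz on a fixed
neighborhood of $[-1,1]$. Thus $R^nf-R^ng\to0$ uniformly, and likewise for
$\tilde f$.
\end{proof}

\begin{lemma}\label{c2}
The sequence $\{R^nf\}$, for large $n$, is relatively compact in
$C^2([-1,1])$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_n$. By Proposition \ref{uniform}, $|\sigma|$ is comparable
to $\beta$, so the length of $Y=U(Z)/\sigma^2$ lies between two positive
constants. For $y\in Y$ and $1\leq j\leq q$, put
$x_j(y)=f^{j-1}(v-\sigma^2y)$. This is a $C^2$ diffeomorphism from $Y$ onto
$\psi(Z^{(j)})$. We have $R^nf=A_n\circ B_n$, where
\[
A_n=\frac{x_q}{\sigma},\qquad B_n(x)=\frac{v-f(\sigma x)}{\sigma^2} .
\]
Since $f''$ is continuous, $B_n(x)\to\varphi'(0)^2x^2$ in $C^2([-1,1])$. The
interval $Y$ contains $[0,\beta^2/\sigma^2]$. As $h_n(0)$ stays away from $1$,
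for large $n$ it contains a fixed interval $[0,y_0]$ with
$y_0>\varphi'(0)^2$. It suffices to show that $\{A_n\}$ is relatively compact
in $C^2([0,y_0])$.

The function $\zeta(x)=xf''(x)/f'(x)-1$ is bounded and tends to $0$ at $0$.
The chain rule gives
\begin{equation}\label{nonlin}
\frac{x_i''}{x_i'}=\sum_{j<i}\frac{x_j'}{x_j}
+\sum_{j<i}\zeta(x_j)\frac{x_j'}{x_j} .
\end{equation}
For $j<q$ we have
$\int_Y|x_j'/x_j|=m(\psi(Z^{(j)}))\leq e^\kappa m(Z^{(j)})$. Since
$M<\infty$, all the maps $x_i$ have bounded distortion, and so do the maps
$\log|x_j|$ for $j<q$. Hence $|x_j'/x_j|\leq Cm(Z^{(j)})$ on $Y$, and the
functions in (\ref{nonlin}) are uniformly bounded. It follows that
\[
\Big|\Big(\frac{x_j'}{x_j}\Big)'\Big|
=\Big|\frac{x_j'}{x_j}\Big|\,\Big|\frac{x_j''}{x_j'}-\frac{x_j'}{x_j}\Big|
\leq C'm(Z^{(j)}).
\]
Take $i=q$ in (\ref{nonlin}). The first sum is uniformly Lipschitz, and the
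second tends to $0$ uniformly by (\ref{vanish}) with $\xi=\zeta\circ\psi$. So
$\{A_n''/A_n'\}$ is relatively compact in the uniform norm. The maps $A_n$ are
uniformly bounded and have bounded distortion, so the $A_n'$ are uniformly
bounded as well. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $f,\tilde f\in\cU$ be infinitely renormalizable of bounded type, with the
same combinatorics. Then
\[
\lim_{n\to\infty}\|R^nf-R^n\tilde f\|_{C^2([-1,1])}=0 ,
\]
and the closure of the critical orbit of $f$ has Lebesgue measure zero. In the
period doubling case $R^nf\to f_*$ in $C^2([-1,1])$. Consequently $f_*$ is the
only fixed or periodic point of period doubling renormalization in $\cU$.
\end{thm}

\begin{proof}
By Lemma \ref{c2}, the differences $R^nf-R^n\tilde f$ form a relatively
compact sequence in $C^2$. By Proposition \ref{uniform}, its only accumulation
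point is $0$. The closure of the critical orbit is covered by the images under
$\psi$ of the blocks of any level, so it has measure zero by Corollary
\ref{geometry}. In the period doubling case we take $\tilde f=f_*$, for which
$R^nf_*=f_*$. A periodic point of renormalization is infinitely
renormalizable and equals infinitely many of its own renormalizations, so it
equals $f_*$.
\end{proof}

\section{Conclusion}

Theorem \ref{main} and the examples of \cite{cmmt} together locate the
threshold for period doubling universality. Renormalization is chaotic on
$C^{1+\mathrm{Lip}}$ maps with a quadratic tip, whereas on $C^2$ maps every
infinite orbit converges to $f_*$. (The renormalizations in \cite{cmmt} are
restrictions of ours, up to an affine change of coordinates, so the choice of
normalization does not matter.) No rate can be added to the theorem, because
\cite{cmmt} shows that the convergence may be arbitrarily slow.

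Two questions are not settled here. Our estimates deteriorate with $N$,
through the iterate $\chi^N$ in Lemma \ref{annulus}, so they give no a priori
bounds for maps in $\cU$ of unbounded type. They also use the cyclic
structure of the blocks, through (\ref{mirror}), and say nothing about maps in
$\cU$ which are only finitely renormalizable.

\end{document}
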